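\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diver}{div}

\begin{document}
\title{The optimal remainder in Weyl's law for elliptic systems with H\"older coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the best remainder in Weyl's law that is valid for all self-adjoint elliptic systems with $C^{0,\alpha}$ coefficients on closed manifolds of dimension $n\ge2$. For $0<\alpha\le1$ the counting function satisfies
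\[
\cN(\lambda)=W\lambda^n+O(\lambda^{n-\alpha}).
\]
For $\alpha<1$ and any $\gamma>\alpha$, the remainder $O(\lambda^{n-\gamma})$ fails for some real second order system, and also for some scalar operator of higher order. Thus Lipschitz continuity is the exact H\"older threshold for H\"ormander's remainder $O(\lambda^{n-1})$ in either class. For scalar second order equations, we show that H\"ormander's remainder can fail for $\alpha<2/3$ in every dimension, and for $\alpha<\sqrt3-1$ in dimension two. The upper bound extends to Hodge--Maxwell systems with anisotropic coefficients.
\end{abstract}

\section{Introduction}
Among the spectral properties of an elliptic operator on a closed $n$-dimensional manifold, the most basic is the distribution of the large eigenvalues. Consider a self-adjoint elliptic system of order $2m$, given locally by
\begin{equation}\label{eq:system}
\sum_{|I|,|J|\le m}D^I\big(a_{IJ}(x)D^Ju\big)=E\,\rho(x)u,
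\end{equation}
and let $\cN(\lambda)$ be the number of eigenvalues $E\le\lambda^{2m}$. For smooth coefficients,
\begin{equation}\label{eq:hormander}
\cN(\lambda)=W\lambda^n+O(\lambda^{n-1}),
\end{equation}
where $W$ is a phase space volume. This is due to H\"ormander \cite{Hormander} for scalar operators and to Ivrii \cite{IvriiLNM} for general systems, and the round sphere shows that the order of the remainder is sharp. The leading term makes sense for continuous coefficients, and it is an old problem to decide how the remainder depends on their regularity.

For $C^{0,\alpha}$ coefficients, remainders $O(\lambda^{n-\theta})$ with some $\theta=\theta(\alpha)>0$ were obtained by M\'etivier \cite{Metivier}, among others. Zielinski \cite{Z1} reached every $\theta<\alpha$, see also \cite{Miyazaki}. The estimate \eqref{eq:hormander} itself is known when the first derivatives of the coefficients are H\"older continuous \cite{Z2}, or have a suitable logarithmic modulus of continuity \cite{IvriiIMRN,BI}. We refer to \cite{Mikkelsen} for a recent account, and to \cite{FL,JL} for the parallel problem in which the boundary is rough. Two questions are left by these results. Is the value $\theta=\alpha$ attained, in particular for Lipschitz coefficients? And is the barrier at $\theta=\alpha$ real, or only a limitation of the proofs? The second question is a genuine one when $n\ge2$. Oscillations of size $\lambda^{-\alpha}$ at the scale of a wavelength can move eigenvalues by a relative amount $\lambda^{-\alpha}$, but a given oscillation resonates with very few directions, and its effect on the other waves is of higher order.

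Our main results, Theorem \ref{thm:upper} and Theorem \ref{thm:lower}, answer both questions. The first bounds the remainder by the modulus of continuity of the coefficients at one wavelength, with no loss. The second gives explicit obstructions. Theorem \ref{thm:maxwell} carries the upper bound over to Hodge--Maxwell systems. For H\"older coefficients the outcome is as follows.

\begin{theorem}\label{thm:intro}
Let $n\ge2$ and $0<\alpha\le1$.
\begin{enumerate}[(i)]
\item Every self-adjoint elliptic system \eqref{eq:system} with $C^{0,\alpha}$ coefficients on a closed $n$-manifold satisfies
\[
\cN(\lambda)=W\lambda^n+O(\lambda^{n-\alpha}).
\]
\item Let $\alpha<1$ and $\gamma>\alpha$. On the torus $\mathbb T^n$ there are a second order system and a scalar operator of higher order, both with real $C^{0,\alpha}$ coefficients, for which
\[
\limsup_{\lambda\to\infty}\ \lambda^{\gamma-n}\,|\cN(\lambda)-W\lambda^n|=\infty .
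\]
\end{enumerate}
In particular, \eqref{eq:hormander} holds for all second order systems with $C^{0,\alpha}$ coefficients if and only if $\alpha=1$, and the same is true for scalar operators of arbitrary order.
\end{theorem}

We know of no earlier examples in dimension $n\ge2$ that limit the remainder in this way. The size of the system, or the order of the scalar operator, in (ii) depends on $\alpha$ and $\gamma$. When both size and order are fixed we obtain bounds for the threshold but do not determine it, see Remark \ref{rem:fixed}. The upper bound is proved only on manifolds without boundary.

There are two separate difficulties. For the upper bound, the coefficients can be smoothed only at the scale $1/\lambda$. The second derivatives then remain so large that the Hamiltonian flow is of no use on the required time scale. We use instead the regularity of the symbol in the \emph{frequency} variable. In a thin tube of frequencies around a direction $e$, all waves travel forward in that direction. We extend the operator from the tube to a model with this property at all frequencies, and conjugation by $e^{\sigma x\cdot e}$ then moves the spectrum of the model off the real axis without changing traces. This is a form of the Combes--Thomas conjugation \cite{CT}, and the positivity behind it is Ivrii's microhyperbolicity \cite{IvriiLNM}. In the comparison with the true operator, the first order error involves the model only, and the rest is quadratic.

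For the lower bound, we have to trap more than $\lambda^{n-1}$ waves at a single frequency. Our building blocks come from known constructions: the one-dimensional oscillating coefficients of Colombini--Spagnolo \cite{CS} and Castro--Zuazua \cite{CZ}, the wave guides of Smith--Sogge \cite{SS} and Smith--Tataru \cite{ST}, and De Giorgi's device \cite{DG} of reading off the coefficients from a solution. The new points are to apply them to symbols whose level surfaces are flat to high order, so that trapping in the transverse directions is almost free, and to bend the guides into spheres.

Section \ref{sec:notation} fixes the notation. Section \ref{sec:symbols} introduces the symbols and reduces the upper bound to operators with smooth, slowly varying coefficients. Section \ref{sec:estimates} contains the trace estimates and the three trapping constructions. The main results are deduced in Section \ref{sec:main}.

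\section{Notations}\label{sec:notation}
Let $n\ge2$, $m\ge1$ and $N\ge1$ be integers.
\begin{itemize}
\item $M$ is a closed smooth $n$-manifold with a smooth complex vector bundle of rank $N$. We fix finitely many trivializing charts, each identified with the ball $B_2\subset\R^n$ and extending past its closure. We also fix smooth real functions $\psi_i$, supported in the corresponding balls $B_1$, with $\sum_i\psi_i^2=1$. We write $D=-i\nabla$ and $\mathbb T^n=\R^n/\mathbb Z^n$.

\item The eigenvalue problem is understood in the weak sense.
\begin{definition}
An \textbf{elliptic system} of order $2m$ is given by continuous density-valued Hermitian forms on the bundle of $m$-jets and on the bundle itself. Their integrals are denoted by $q$ and $g$, so that in a chart
\[
q(u)=\sum_{|I|,|J|\le m}\int\langle a_{IJ}D^Ju,D^Iu\rangle\,dx,\qquad g(u)=\int\langle\rho u,u\rangle\,dx .
\]
We require the matrices $\rho(x)$ and $a(x,\xi)=\sum_{|I|=|J|=m}a_{IJ}(x)\xi^{I+J}$, $\xi\ne0$, to be positive definite.
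\end{definition}
By G\aa rding's inequality, $q$ is closed and semibounded on $H^m$, and it has discrete spectrum relative to $g$. The function $\cN(\lambda)$ counts the eigenvalues $\le\lambda^{2m}$ with multiplicity, and
\[
W=(2\pi)^{-n}\int_{T^*M}\#\{\text{eigenvalues of }\rho(x)^{-1}a(x,\xi)\text{ in }(0,1]\}\,dx\,d\xi .
\]

\item $\omega(t)$ is the largest oscillation of the coefficients $a_{IJ},\rho$ between points of a chart at distance at most $t$. Throughout,
\[
\eps=\eps(\lambda)=\omega(1/\lambda)+1/\lambda .
\]
The parameter $\lambda$ is large, so $\eps$ is small. Constants in $O(\cdot)$ and $\lesssim$ do not depend on $\lambda$.

\item $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the operator, trace and Hilbert--Schmidt norms. For operators, $O(\cdot)$ refers to the operator norm. We put $\operatorname{Re}T=(T+T^*)/2$ and $\operatorname{Im}T=(T-T^*)/2i$.

\item For $\psi\in C_c^\infty(\R^n)$ we write $\psi_\lambda(x)=\psi(x/\lambda)$. For a matrix symbol $c$,
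\[
\Op(c)u(x)=(2\pi)^{-n}\int e^{ix\cdot\xi}c(x,\xi)\hat u(\xi)\,d\xi .
\]
\end{itemize}

\section{Symbol spaces}\label{sec:symbols}
\subsection{Slowly varying symbols}
Let $S$ be the class of matrix symbols on $\R^n\times\R^n$, depending on $\lambda$, all of whose derivatives of order $\ge0$ are bounded uniformly in $\lambda$. We say that $c\in S_\eps$ if $c\in S$ and $\eps^{-1}\nabla_xc\in S$. We denote by $[c]_k$ the sum of the $C^k$ norms of $c$ and $\eps^{-1}\nabla_xc$. Finally, we write
\[
T\simeq c\qquad\text{if}\qquad T=\Op(c+\eps r)\ \text{ with }\ c\in S_\eps,\ r\in S .
\]
Note that $\psi_\lambda\in S_\eps$, because $\eps\ge1/\lambda$.

\begin{proposition}\label{prop:calculus}
There is $k_0=k_0(n)$ such that the following hold.
\begin{enumerate}[(i)]
\item $\|\Op(c)\|\lesssim[c]_{k_0}$ and $\|\Op(c)\Op(c')-\Op(cc')\|\lesssim\eps[c]_{k_0}[c']_{k_0}$.
\item If $T\simeq c$ and $T'\simeq c'$, then $TT'\simeq cc'$ and $T^*\simeq c^*$.
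\item If $T=T^*\simeq c$, $c=c^*\ge t$ and $t'<t$, then $T\ge t'$ for large $\lambda$.
\item For scalar $\psi,\chi\in C_c^\infty(\R^n)$, we have $\|\chi(D)\psi_\lambda\|_1\lesssim\lambda^n$ and
\[
\tr\big(\psi_\lambda\Op(c)\chi(D)\big)=(2\pi)^{-n}\iint\psi_\lambda(x)\chi(\xi)\tr c(x,\xi)\,dx\,d\xi .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
By the Calder\'on--Vaillancourt theorem \cite{CV}, $\|\Op(c)\|$ is bounded by a $C^k$ norm of $c$, with $k=k(n)$. The symbol of $\Op(c)\Op(c')-\Op(cc')$ is the oscillatory integral
\[
(2\pi)^{-n}\sum_j\int_0^1\iint e^{-iy\cdot\eta}\,\partial_{\xi_j}c(x,\xi+t\eta)\,D_{x_j}c'(x+y,\xi)\,dy\,d\eta\,dt .
\]
Each of its $C^k$ norms is bounded by a product of finite norms of $c$ and $\nabla_xc'$, see \cite[Chapter 2]{Kumanogo}. The first order remainder for the adjoint contains an $x$-derivative in the same way. This gives (i) and (ii).

For (iii), take $t'<t''<t$ and $d=(c-t'')^{1/2}\in S_\eps$. Then $T-t''=\Op(d)^*\Op(d)+O(\eps)$. For (iv), split $\psi_\lambda$ into $O(\lambda^n)$ smooth pieces of unit size. Each contributes an operator whose kernel, after a translation, lies in a bounded set of Schwartz functions. The trace is the integral of the kernel over the diagonal.
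\end{proof}

\subsection{Regular families and approximation}
Given smooth inner products $\rho_\lambda$ on the bundle and one of our charts, define
\[
(\mathcal Ju)(x)=\lambda^{-n/2}\rho_\lambda(x/\lambda)^{1/2}u(x/\lambda)\quad\text{for }x\in B_{2\lambda},\qquad \mathcal Ju=0\quad\text{elsewhere}.
\]
This identifies the $L^2$ sections over the chart isometrically with $L^2(B_{2\lambda};\mathbb C^N)$.

\begin{definition}
A \textbf{regular family} consists of differential operators $H_\lambda$ of order $2m$ with smooth coefficients, self-adjoint with respect to $\rho_\lambda$, with the following properties.
\begin{enumerate}[(a)]
\item $H_\lambda\ge-\frac12$, and $H_\lambda$ has $O(\lambda^n)$ eigenvalues $\le3$.
\item In each chart, $\mathcal J$ transforms $H_\lambda$ into $\sum_{|I|\le2m}c_I(x)D^I$. On $B_{2\lambda}$, the $c_I$ satisfy the bounds of $S_\eps$ if $|I|=2m$, and those of $\eps S$ if $|I|<2m$. The Hermitian matrix $p(x,\xi)=\sum_{|I|=2m}c_I(x)\xi^I$ satisfies $p\gtrsim|\xi|^{2m}$.
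\end{enumerate}
We write $\nu_\lambda(E)$ for the number of eigenvalues $\le E$ of $H_\lambda$, and $W_\lambda$ for the Weyl constant of $\lambda^{2m}H_\lambda$.
\end{definition}
By homogeneity, for $E>0$,
\begin{equation}\label{eq:volume}
(2\pi)^{-n}\sum_i\iint(\psi_i)_\lambda^2\ \#\{\text{eigenvalues of }p(x,\xi)\text{ in }(0,E]\}\,dx\,d\xi=W_\lambda E^{\frac n{2m}}\lambda^n .
\end{equation}

\begin{lemma}[Approximation lemma]\label{lem:approx}
For every elliptic system there is a regular family such that
\[
\nu_\lambda(1-C\eps)\le\cN(\lambda)\le\nu_\lambda(1+C\eps)\qquad\text{and}\qquad|W_\lambda-W|\lesssim\eps .
\]
\end{lemma}
\begin{proof}
Mollify the coefficients of $q$ and $g$ at the scale $1/\lambda$, using the partition of unity. They change by $O(\eps)$, and the derivatives of order $j\ge1$ of the new coefficients are $O(\eps\lambda^j)$. Let $q_\lambda,g_\lambda$ be the new forms and $\lambda^{2m}H_\lambda$ the associated operator. After rescaling, each derivative of a coefficient is $O(\eps)$, and each original lower order term carries a factor $1/\lambda$. Thus (b) follows from the Leibniz rule.

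Choose $C_0$ such that $q+C_0g$ is equivalent to the square of the $H^m$ norm. The ratios $(q_\lambda+C_0g_\lambda)/(q+C_0g)$ and $g_\lambda/g$ are $1+O(\eps)$. Since $C_0\lambda^{-2m}\lesssim\eps$, the min--max principle gives the two inequalities. It also gives (a), by comparison with the $H^m$ norm. The eigenvalues of the principal symbol change by a factor $1+O(\eps)$, so the estimate for $W_\lambda$ follows by homogeneity.
\end{proof}

\section{Crucial estimates}\label{sec:estimates}
The first two subsections prove the upper bound for regular families. The other two construct the examples.

\subsection{Estimates in a frequency tube}
Fix a regular family and a chart. Composing $p(\cdot,\xi)$ with the dilate by $\lambda$ of a fixed compactly supported smooth map $\R^n\to B_2$ that is the identity on $B_1$, we extend $p$ from $B_\lambda$ to all $x\in\R^n$ with the same bounds. Choose $0<r_0<r_1$, independent of $\lambda$, such that
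\begin{equation}\label{eq:radii}
p\le\tfrac14\ \text{ for }|\xi|\le2r_0,\qquad p\ge4\ \text{ for }|\xi|\ge r_1 .
\end{equation}
For a unit vector $e$, write $\xi=\xi_ee+\xi'$ with $\xi'\perp e$, and $\partial_e=e\cdot\nabla_\xi$. By homogeneity, $\partial_ep(x,te)=2mt^{2m-1}p(x,e)$. Hence there is $r_2>0$ such that $\partial_ep\gtrsim1$, as a Hermitian matrix, when $r_0/8\le\xi_e\le4r_1$ and $|\xi'|\le2r_2$. Set
\[
U_e=\{r_0/4<\xi_e<3r_1,\ |\xi'|<r_2\}.
\]
Choose a smooth $h:\R\to[r_0/8,4r_1]$ such that $h'$ has compact support, $0\le h'\le1$, and $h(t)=t$ on $[r_0/4,3r_1]$. Choose also $\kappa\in C_c^\infty(e^\perp;e^\perp)$ with $|\kappa|\le2r_2$ and $\kappa(\xi')=\xi'$ for $|\xi'|\le r_2$. The model symbol and the model operator are
\[
\tilde p(x,\xi)=\xi_e-h(\xi_e)+p\big(x,h(\xi_e)e+\kappa(\xi')\big),\qquad P=D_e+\operatorname{Re}\Op(\tilde p-\xi_e),
\]
where $D_e=e\cdot D$. Then $\tilde p-\xi_e\in S_\eps$, the operator $P$ is self-adjoint, and
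\begin{equation}\label{eq:oneway}
\tilde p=p\ \text{ for }\xi\in U_e,\qquad \partial_e\tilde p=1-h'+h'\,(\partial_ep)\big(x,he+\kappa\big)\ge c_0>0\ \text{ everywhere}.
\end{equation}

The point of the next lemma is its uniformity up to the real axis.

\begin{lemma}[Model estimate]\label{lem:model}
Let $z\notin\R$, $|z|\le6$, and $\psi,\chi\in C_c^\infty(\R^n)$. Let $\mathcal W$ be a product of a fixed number of operators $T_j\simeq c_j$ and at most two factors $(P-z)^{-1}$. Let $w$ be the product, in the same order, of the $c_j$ and of $(\tilde p-z)^{-1}$. Then, uniformly in $z$,
\[
\tr\big(\psi_\lambda\mathcal W\chi(D)\big)=(2\pi)^{-n}\iint\psi_\lambda\chi\tr w\,dx\,d\xi+O(\eps\lambda^n),
\]
and the integral is $O(\lambda^n)$.
\end{lemma}
\begin{proof}
We assume $\operatorname{Im}z<0$. In the other case replace $\sigma$ by $-\sigma$ below. Consider the derivation
\[
\partial T=\frac d{dt}\Big|_{t=0}e^{-itx\cdot e}\,T\,e^{itx\cdot e},\qquad\text{so that}\qquad\partial\Op(c)=\Op(\partial_ec).
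\]
For an integer $L$, to be chosen depending only on $n$, and $0\le\sigma\le1$, put
\[
T_\sigma=\sum_{l=0}^L\frac{(i\sigma)^l}{l!}\,\partial^lT .
\]
We define $c_\sigma$ for symbols in the same way, with $\partial_e$ in place of $\partial$. Then
\begin{equation}\label{eq:dbar}
(\partial_\sigma-i\partial)T_\sigma=-\frac{i(i\sigma)^L}{L!}\,\partial^{L+1}T .
\end{equation}

For $l\ge1$ the operator $\partial^lP\simeq\partial_e^l\tilde p$ is bounded and self-adjoint. By \eqref{eq:oneway} and Proposition \ref{prop:calculus}(iii), $\partial P\ge c_0/2$. So there is $\sigma_0>0$, independent of $\lambda$, such that
\[
\operatorname{Im}P_\sigma\ge c_0\sigma/4,\qquad\operatorname{Im}\tilde p_\sigma\ge c_0\sigma/4\qquad\text{for }0\le\sigma\le\sigma_0 .
\]
Since $P_\sigma$ is a bounded perturbation of $D_e$, the inverses $R_\sigma=(P_\sigma-z)^{-1}$ and $r_\sigma=(\tilde p_\sigma-z)^{-1}$ exist for $0\le\sigma\le\sigma_0$, and both are $O(1/\sigma)$. Differentiating, we find $[r_\sigma]_{k_0}\lesssim\sigma^{-k_0-2}$. Now $\Op(r_\sigma)D_e=\Op(r_\sigma\xi_e)$, so Proposition \ref{prop:calculus}(i) gives $\Op(r_\sigma)(P_\sigma-z)=1+O(\eps\sigma^{-k_0-2})$. Therefore
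\begin{equation}\label{eq:parametrix}
R_\sigma=\Op(r_\sigma)+O(\eps\sigma^{-k_0-3}).
\end{equation}
The error in \eqref{eq:parametrix} need not be small, and no relation between $\sigma$ and $\eps$ is assumed.

Consider any product of finitely many operators $T\simeq c$ and at most three factors $R_\sigma$. By \eqref{eq:parametrix} and Proposition \ref{prop:calculus}(i), it differs from the quantization of the product of the symbols by $O(\eps\sigma^{-L_0})$. Here $L_0\ge3$ depends only on $n$; only the implied constant depends on $L$. By Proposition \ref{prop:calculus}(iv),
\begin{equation}\label{eq:compare}
\begin{gathered}
\text{the trace of such a product between cutoffs $\psi_\lambda$ and $\chi(D)$ differs}\\
\text{from the corresponding phase space integral by }O(\eps\sigma^{-L_0}\lambda^n).
\end{gathered}
\end{equation}
We choose $L=L_0$.

Let $\mathcal W_\sigma$ and $w_\sigma$ be obtained by replacing each factor with $(T_j)_\sigma$ or $R_\sigma$, respectively $(c_j)_\sigma$ or $r_\sigma$. Put
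\[
f(\sigma)=\tr\big(\psi_\lambda\mathcal W_\sigma\chi_\sigma(D)\big),\qquad f_0(\sigma)=(2\pi)^{-n}\iint\psi_\lambda\chi_\sigma\tr w_\sigma\,dx\,d\xi .
\]
For fixed $z$, both functions are $C^1$ on $[0,\sigma_0]$. Conjugation by $e^{itx\cdot e}$ preserves traces and fixes $\psi_\lambda$, so $\tr\big(\psi_\lambda\,\partial(\mathcal W_\sigma\chi_\sigma(D))\big)=0$. Hence
\[
f'(\sigma)=\tr\Big(\psi_\lambda\,(\partial_\sigma-i\partial)\big(\mathcal W_\sigma\chi_\sigma(D)\big)\Big).
\]
We expand this by the Leibniz rule, using \eqref{eq:dbar} and
\[
(\partial_\sigma-i\partial)R_\sigma=-R_\sigma\big((\partial_\sigma-i\partial)P_\sigma\big)R_\sigma .
\]
The result is $\sigma^L$ times a finite sum of traces as in \eqref{eq:compare}. The same computation applies to $f_0'$, because the integral of a $\partial_e$-derivative vanishes. It produces exactly the corresponding integrals, each of which is $O(\sigma^{-3}\lambda^n)$. Thus
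\[
|f'-f_0'|\lesssim\eps\lambda^n,\qquad|f_0'|\lesssim\lambda^n\qquad\text{on }(0,\sigma_0].
\]
At $\sigma=\sigma_0$ we have $|f-f_0|\lesssim\eps\lambda^n$ by \eqref{eq:compare}, and $|f_0|\lesssim\lambda^n$. Integration down to $\sigma=0$ finishes the proof.
\end{proof}

We now return to $H=H_\lambda$. Let $\psi$ be the function $\psi_i$ of our chart. By (b) and the Leibniz rule, $\psi_\lambda\mathcal JH=\sum_ID^I\tilde c_I\mathcal J$, where $\tilde c_I=\psi_\lambda c_I$ for $|I|=2m$ and $\tilde c_I\in\eps S$ otherwise. Consequently, whenever $c\,\xi^I\in S_\eps$ for all $|I|\le2m$,
\begin{equation}\label{eq:intertwine}
\Op(c)\psi_\lambda\mathcal JH=T\mathcal J\qquad\text{with}\qquad T\simeq c\,p\,\psi_\lambda .
\end{equation}

\begin{lemma}[Comparison lemma]\label{lem:comparison}
Let $\chi\in C_c^\infty(U_e)$ be real. Let $\tilde\psi,\tilde\chi\in C_c^\infty(\R^n)$ be real and equal to $1$ near $\supp\psi$ and $\supp\chi$, respectively. Put $Y=\chi(D)\psi_\lambda\mathcal J$ and $Z=\tilde\psi_\lambda\tilde\chi(D)$. Then, for $|z|\le6$ and $s=|\operatorname{Im}z|>0$,
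\[
\Big|\tr\big(ZY(H-z)^{-1}Y^*Z^*\big)-(2\pi)^{-n}\iint\psi_\lambda^2\chi^2\tr(p-z)^{-1}dx\,d\xi\Big|\lesssim\Big(\eps+\frac{\eps^2}{s^2}\Big)\lambda^n .
\]
\end{lemma}
\begin{proof}
Let $\Gamma=PY-YH$. By \eqref{eq:intertwine}, $\Gamma=T\mathcal J$ with $T\simeq(\tilde p-p)\chi\psi_\lambda=0$. Since $\mathcal J\mathcal J^*\psi_\lambda=\psi_\lambda$, we obtain
\[
\|\Gamma\|\lesssim\eps,\qquad\Gamma Y^*\simeq0,\qquad YY^*\simeq\psi_\lambda^2\chi^2 .
\]
Write $R=(H-z)^{-1}$ and $\tilde R=(P-z)^{-1}$. Then $YR=\tilde RY+\tilde R\Gamma R$. The adjoint of this identity at $\bar z$ is $RY^*=Y^*\tilde R+R\Gamma^*\tilde R$. Together they give
\begin{equation}\label{eq:three}
YRY^*=\tilde RYY^*+\tilde R\,\Gamma Y^*\tilde R+\tilde R\,\Gamma R\,\Gamma^*\tilde R .
\end{equation}
Place each term between $Z$ and $Z^*$ and take the trace. Lemma \ref{lem:model} applies to the first two. The first gives the stated integral up to $O(\eps\lambda^n)$, and the second is $O(\eps\lambda^n)$ because $\Gamma Y^*\simeq0$. The same lemma yields
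\[
\|Z\tilde R\|_2^2=\|\tilde RZ^*\|_2^2=s^{-1}\big|\operatorname{Im}\tr(Z\tilde RZ^*)\big|\lesssim s^{-1}\lambda^n .
\]
So the third trace is at most $\|Z\tilde R\|_2^2\,\|\Gamma\|^2\,\|R\|\lesssim\eps^2s^{-2}\lambda^n$.
\end{proof}

\subsection{Global estimates}
\begin{theorem}\label{thm:regular}
For a regular family, uniformly in $E\in[\frac34,\frac32]$,
\[
\nu_\lambda(E)=W_\lambda E^{\frac n{2m}}\lambda^n+O(\eps\lambda^n).
\]
\end{theorem}
\begin{proof}
Let $\zeta$ be smooth and nonincreasing, with $\zeta=1$ on $(-\infty,0]$ and $\zeta=0$ on $[1,\infty)$. For $E\in[\frac12,2]$ and $0<\delta\le1$ put
\[
F_\delta(t)=\zeta\big((t-E)/\delta\big)\,\zeta(-1-t),\qquad F=F_\eps .
\]
Then $\nu_\lambda(E)\le\tr F(H)\le\nu_\lambda(E+\eps)$. In view of \eqref{eq:volume}, it suffices to show that
\[
\tr F(H)=(2\pi)^{-n}\sum_i\iint(\psi_i)_\lambda^2\tr F(p)\,dx\,d\xi+O(\eps\lambda^n).
\]
In each chart, the tubes $U_e$ cover the annulus $r_0/2\le|\xi|\le2r_1$. So we can choose a finite smooth real partition $\chi_0^2+\chi_\infty^2+\sum_j\chi_j^2=1$, independent of $\lambda$, with
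\[
\supp\chi_0\subset\{|\xi|<r_0\},\qquad\supp\chi_\infty\subset\{|\xi|>r_1\},\qquad\chi_j\in C_c^\infty(U_{e_j}).
\]
The operators $Y=\chi(D)\psi_\lambda\mathcal J$, taken over all charts and all members $\chi$ of the partitions, satisfy $\sum Y^*Y=1$. It remains to prove that, for each of them,
\begin{equation}\label{eq:piece}
\tr\big(YF(H)Y^*\big)=(2\pi)^{-n}\iint\psi_\lambda^2\chi^2\tr F(p)\,dx\,d\xi+O(\eps\lambda^n).
\end{equation}

\textbf{Case (I): $\chi=\chi_\infty$.} The integral vanishes by \eqref{eq:radii}. Let $u$ be a normalized eigenfunction with eigenvalue $E'\le3$, and put $c=\chi_\infty(p-E')^{-1}$. By \eqref{eq:intertwine},
\[
0=\Op(c)\psi_\lambda\mathcal J(H-E')u=Yu+O(\eps).
\]
There are $O(\lambda^n)$ such eigenfunctions, so the trace is $O(\eps^2\lambda^n)$.

\textbf{Case (II): $\chi=\chi_0$.} Now $F(p)=1$ on $\supp\chi$, so the main term in \eqref{eq:piece} equals $\tr(YY^*)$. Let $0\le\tilde\chi\le1$ be smooth, supported in $\{|\xi|<2r_0\}$, and equal to $1$ on $\supp\chi_0$. Put $P_0=\operatorname{Re}\Op(\tilde\chi p)$. Proposition \ref{prop:calculus}(iii) gives $\|P_0\|\le\frac13$, and \eqref{eq:intertwine} gives $YH=P_0Y+O(\eps)$. Let $\Pi$ be the spectral projection of $H$ for $[\frac12,\infty)$. Multiplying on the right by $H^{-1}\Pi$, we get
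\[
\|Y\Pi\|\le\tfrac23\|Y\Pi\|+O(\eps).
\]
Hence $\|Y\Pi\|\lesssim\eps$, and $|\tr(Y(1-F(H))Y^*)|\le\|Y\Pi\|\,\|Y\|_1\lesssim\eps\lambda^n$.

\textbf{Case (III): $\chi=\chi_j$.} Take $Z$ as in Lemma \ref{lem:comparison}. Since $\|ZY-Y\|\lesssim\eps$ and $\|F(H)\|_1\lesssim\lambda^n$, we may replace $Y$ by $ZY$ in \eqref{eq:piece}. Let $\delta_l=2^l\eps$, choose $l_*$ with $\frac12<\delta_{l_*}\le1$, and write
\[
F=\sum_{l=0}^{l_*}G_l,\qquad G_l=F_{\delta_l}-F_{\delta_{l+1}}\ \ (l<l_*),\qquad G_{l_*}=F_{\delta_{l_*}} .
\]
Each $G_l$ is supported in a subinterval of $[-2,3]$ of length $O(\delta_l)$, and $|G_l^{(k)}|\lesssim\delta_l^{-k}$. Cutting off its Taylor polynomial of degree two in $\operatorname{Im}z$, we obtain an extension $\tilde G_l$, supported where $\operatorname{Re}z\in\supp G_l$ and $s=|\operatorname{Im}z|\le\delta_l$, with $|\bar\partial\tilde G_l|\lesssim s^2\delta_l^{-3}$. We use the Helffer--Sj\"ostrand formula \cite[Chapter 8]{DS},
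\[
G_l(T)=\frac1\pi\int_{\mathbb C}\bar\partial\tilde G_l(z)\,(T-z)^{-1}\,dA(z)\qquad\text{for self-adjoint }T,
\]
both for $T=H$ and for the matrices $T=p(x,\xi)$. By Lemma \ref{lem:comparison}, the contribution of $G_l$ to the error in \eqref{eq:piece} is at most a constant times
\[
\lambda^n\int|\bar\partial\tilde G_l|\Big(\eps+\frac{\eps^2}{s^2}\Big)dA\lesssim\lambda^n\Big(\eps\delta_l+\frac{\eps^2}{\delta_l}\Big).
\]
Both series in $l$ are geometric, and their sum is $O(\eps\lambda^n)$.
\end{proof}

\subsection{Trapped waves}
In this subsection and the next, $M=\mathbb T^n$, $\rho=1$, and the operators have real coefficients and no lower order terms.

\begin{definition}\label{def:conc}
A constant coefficient elliptic system $H_0$ of order $2m$ \textbf{concentrates at rate} $(\beta,\gamma)$ if, for every open cube $Q\subset\mathbb T^n$ and all large $\lambda$, there exist
\begin{enumerate}[(a)]
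\item a smooth real symmetric perturbation of the coefficients, compactly supported in $Q$, which tends to $0$ in $C^{0,\alpha}$ as $\lambda\to\infty$ for every $\alpha<\beta$;
\item a subspace $\mathcal V\subset C_c^\infty(Q;\mathbb C^N)$ with $\dim\mathcal V\ge\lambda^{n-\gamma}(\log\lambda)^{-C}$, on which the perturbed operator $H$ satisfies
\begin{equation}\label{eq:quasi}
\|(H-\lambda^{2m})u\|_{L^2}\le\|u\|_{L^2}.
\end{equation}
\end{enumerate}
\end{definition}

Below, $0<\beta<1$, $K=\log\lambda$, $\tau=\lambda^{-\beta}$ and $x=(x_1,x')$. Note that $e^{-cK^2}$ decays faster than every power of $\lambda$. To verify (a) we use the elementary implication, for $\ell\le1$,
\begin{equation}\label{eq:holder}
|f|\lesssim K^C\ell^\beta,\quad|\nabla f|\lesssim K^C\ell^{\beta-1}\qquad\Longrightarrow\qquad\|f\|_{C^{0,\alpha}}\lesssim K^C\ell^{\beta-\alpha}.
\end{equation}
The length $\ell$ will be a negative power of $\lambda$. The hypotheses of \eqref{eq:holder} are preserved by sums of functions with disjoint supports.

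\begin{lemma}[Scalar operators]\label{lem:scalar}
The operator $H_0=D_1^{2m}+(-\Delta_{x'})^m$ concentrates at rate
\[
\Big(\beta,\ \beta+\frac{(n-1)\beta}{2m+\beta}\Big).
\]
\end{lemma}
\begin{proof}
We first trap a wave in the variable $t=\lambda x_1$. Let $\Sigma:\R\to\R$ be smooth, constant near each zero of $\cos t$, and such that $\Sigma(t+\pi)=\Sigma(t)+1$. Put
\[
G(t)=e^{-\tau^2\Sigma(t)^2/2},\qquad\Phi(t)=G(t)\cos t,\qquad\varphi=\Phi^{(m)} .
\]
For $|t|\le2K/\tau$ and $j\ge1$ we have $G^{(j)}/G=O(K\tau)$. Thus $(-1)^m\Phi^{(2m)}=G\,(\cos t+r(t))$, where $r$ and its derivatives are $O(K\tau)$, and $r$ vanishes in a fixed neighborhood of the zeros of $\cos t$. Therefore
\[
a(t)=\frac{\cos t}{\cos t+r(t)},
\]
set equal to $1$ in that neighborhood, is smooth. The function $a-1$ and its derivatives are $O(K\tau)$, and $(-1)^ma\,\Phi^{(2m)}=\Phi$. Differentiating $m$ times gives
\[
(-1)^m\big(a\varphi^{(m)}\big)^{(m)}=\varphi .
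\]

For the transverse variables, put $\ell=\lambda^{-2m/(2m+\beta)}$, so that $(\lambda\ell)^{-2m}=\ell^\beta$. Let $v(y)=e^{-|y|^2/2}$ on $\R^{n-1}$. Then $(-\Delta)^mv=\mathcal Pv$ for a polynomial $\mathcal P$ of degree $2m$. Define
\[
b(x')=1-\ell^\beta\mathcal P(x'/\ell),\qquad u(x)=\varphi(\lambda x_1)\,v(x'/\ell),\qquad\mathcal B=\Big\{|x_1|\le\frac K{\tau\lambda},\ |x'|\le K\ell\Big\}.
\]
On $2\mathcal B$ we have the exact equation
\[
D_1^m\big(a(\lambda x_1)b(x')D_1^mu\big)+(-\Delta_{x'})^mu=\big(\lambda^{2m}b+\ell^{-2m}\mathcal P(x'/\ell)\big)u=\lambda^{2m}u .
\]
Let $\vartheta$ be a rescaled fixed cutoff function, equal to $1$ on $\mathcal B$ and supported in $2\mathcal B$. Replace the coefficient $1$ of $D_1^m\cdot D_1^m$ by
\[
1+\vartheta\,(ab-1)=1+\vartheta\,(a-1)b+\vartheta\,(b-1).
\]
Since $1/\lambda\le\ell\le1/(\tau\lambda)$, the first perturbation satisfies \eqref{eq:holder} at the length $1/\lambda$, and the second at the length $\ell$.

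The function $\vartheta(2x)u(x)$ is supported in $\mathcal B$, has $L^2$ norm at least $\lambda^{-C}$, and solves the perturbed equation outside $\mathcal B\setminus\frac12\mathcal B$. On that set, $u$ and its derivatives up to order $2m$ are $O(\lambda^Ce^{-cK^2})$. So \eqref{eq:quasi} holds for this function.

Now repeat the construction in disjoint translates of $2\mathcal B$ contained in $Q$. The supports are disjoint, so \eqref{eq:quasi} holds on the span of the translated functions. The number of translates is at least
\[
c_QK^{-n}\,\tau\lambda\,\ell^{1-n}=c_QK^{-n}\lambda^{\,n-\beta-\frac{(n-1)\beta}{2m+\beta}} .\qedhere
\]
\end{proof}

The surface $\xi_1^{2m}+|\xi'|^{2m}=1$ is flat to order $2m$ at its poles. A second order system can have the same feature. For $k\ge1$, let $u=(u_0,\dots,u_k)$ with $u_j$ valued in $\R^2\otimes(\R^{n-1})^{\otimes j}$, and put $u_{k+1}=0$. Define
\begin{equation}\label{eq:chain}
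q_0(u)=\int|\partial_1u|^2+|Bu|^2,\qquad(Bu)_j=\partial_1u_{j+1}-\nabla'u_j\quad(0\le j\le k),
\end{equation}
where $\nabla'=\nabla_{x'}$. We extend $q_0$ to complex functions as a Hermitian form. Its symbol is at least $\xi_1^2$, and equals $|\xi'|^2$ when $\xi_1=0$. So \eqref{eq:chain} is an elliptic system of size $N=2\sum_{j=0}^k(n-1)^j$.

\begin{lemma}[Second order systems]\label{lem:systems}
The system \eqref{eq:chain} concentrates at rate
\[
\Big(\beta,\ \beta+\frac{(n-1)\beta}{k+1}\Big).
\]
\end{lemma}
\begin{proof}
Write $Bu=B_0\nabla u$ and $H_0=-\diver A_0\nabla$, where $B_0$ and $A_0$ are real and $A_0$ is symmetric. We first work at frequency one. Put $\mu=\tau^{1/(k+1)}$ and
\[
G(x)=e^{-(\tau^2x_1^2+\mu^2|x'|^2)/2},\qquad\Phi=G\,(\cos x_1,\sin x_1),\qquad V_j=\partial_1^{\,k-j}(\nabla')^j\Phi,\qquad U=\partial_1V .
\]
All components of $BU$ vanish except $(BU)_k=-\partial_1(\nabla')^{k+1}\Phi$. Moreover,
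\[
H_0U-U=-\diver F,\qquad F=(\partial_1^2V+V)\otimes e_1+B_0^TBU .
\]
Let $\mathcal B=\{|x_1|\le K/\tau,\ |x'|\le K/\mu\}$. Every term of $\partial_1^2V+V$ contains an $x_1$-derivative of $G$, and every term of $BU$ contains $k+1$ derivatives of $G$ in $x'$. Since $K\tau$ and $K\mu$ tend to zero, we have on $2\mathcal B$
\[
|F|+|\nabla F|\lesssim K^{k+1}\tau\,G,\qquad|\nabla U|+|\nabla^2U|\lesssim G,\qquad|\nabla U|\ge|\partial_1^{k+2}\Phi|\ge G/2 .
\]
With $X=\nabla U$, define the real symmetric matrix field
\[
A_1=-\frac{F\otimes X+X\otimes F}{|X|^2}+\frac{(F\cdot X)\,X\otimes X}{|X|^4}.
\]
Then $A_1\nabla U=-F$ and $|A_1|+|\nabla A_1|\lesssim K^{k+1}\tau$. Hence $-\diver\big((A_0+A_1)\nabla U\big)=U$ on $2\mathcal B$.

Take a cutoff $\vartheta$ for $\mathcal B$ as in the previous proof. We use the coefficients $A_0+(\vartheta A_1)(\lambda x)$ and the function $\vartheta(2\lambda x)U(\lambda x)$. The perturbation satisfies \eqref{eq:holder} at the length $1/\lambda$. The function has $L^2$ norm at least $\lambda^{-C}$ and solves the equation with eigenvalue $\lambda^2$ up to an error $O(\lambda^Ce^{-cK^2})$. Finally, $Q$ contains at least $c_QK^{-n}\tau\mu^{n-1}\lambda^n$ disjoint translates of $2\lambda^{-1}\mathcal B$, which is the claimed number.
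\end{proof}

For the Laplacian in dimensions $n\ge3$, it is more efficient to guide the waves along spheres.

\begin{lemma}[Spherical guides]\label{lem:shells}
The scalar operator $H_0=-\Delta$ concentrates at rate $\big(\beta,\frac{4\beta}{2+\beta}\big)$.
\end{lemma}
\begin{proof}
Put $\ell=\lambda^{-2/(2+\beta)}$ and $R=\ell^{1-\beta}$. Then
\[
\ell/R=(\lambda\ell)^{-2}=\ell^\beta,\qquad(\lambda R)^{-1}\le\ell^\beta .
\]
Let $r=|x|$ and $A=I+(b(r)-1)(I-x\otimes x/r^2)$. If $\mathcal Y$ is a spherical harmonic of degree $l$ and $\Lambda=l(l+n-2)$, then
\[
-\diver A\nabla\big(r^{\frac{1-n}2}v(r)\mathcal Y\big)=r^{\frac{1-n}2}\Big(-v''+\frac{b\Lambda+c_n}{r^2}\,v\Big)\mathcal Y,\qquad c_n=\frac{(n-1)(n-3)}4 .
\]
Given $r_*\in[R,2R]$, take $l=\lfloor\lambda r_*\rfloor$, $y=(r-r_*)/\ell$, $v=e^{-y^2/2}$ and
\[
b(r)=\frac{r^2}\Lambda\Big(\lambda^2-\frac{1-y^2}{\ell^2}\Big)-\frac{c_n}\Lambda .
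\]
Then $r^{(1-n)/2}v\,\mathcal Y$ solves the equation with eigenvalue $\lambda^2$ exactly, for every $\mathcal Y$ of degree $l$. Since $\Lambda=\lambda^2r_*^2\big(1+O((\lambda R)^{-1})\big)$, we have
\[
|b-1|\lesssim K^2\ell^\beta,\qquad|b'|\lesssim K^2\ell^{\beta-1}\qquad\text{for }|y|\le2K .
\]
Cut off $b-1$ between $|y|=K$ and $|y|=2K$, and cut off $v$ between $|y|=K/2$ and $|y|=K$. The perturbation satisfies \eqref{eq:holder}. The error in the radial equation is $O(\lambda^Ce^{-cK^2})$, so \eqref{eq:quasi} holds for all $\mathcal Y$ of degree $l$. These form a space of dimension at least $c(\lambda R)^{n-2}$.

We can place $cR/(K\ell)$ disjoint shells of this kind in the ball $B_{3R}$, and $c_QR^{-n}$ disjoint translates of this ball in $Q$. The total dimension is at least
\[
c_Q\,\frac{\lambda^{n-2}}{KR\ell}=c_QK^{-1}\lambda^{n-2}\ell^{\beta-2}=c_QK^{-1}\lambda^{\,n-\frac{4\beta}{2+\beta}}.\qedhere
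\]
\end{proof}

\subsection{Superposition}
\begin{lemma}\label{lem:superposition}
Suppose that $H_0$ concentrates at rate $(\beta,\gamma_*(\beta))$ for every $\beta\in(0,1)$, where $\gamma_*$ is continuous. Let $\alpha\in(0,1)$ satisfy $\gamma_*(\alpha)<1$. Then there is an elliptic system with real coefficients, arbitrarily close to those of $H_0$ in $C^{0,\alpha}$, such that
\begin{equation}\label{eq:failure}
\limsup_{\lambda\to\infty}\ \lambda^{\gamma-n}\,|\cN(\lambda)-W\lambda^n|=\infty\qquad\text{for every }\gamma>\gamma_*(\alpha).
\end{equation}
\end{lemma}
\begin{proof}
Take disjoint cubes $Q_j$, exponents $\beta_j\in(\alpha,1)$ decreasing to $\alpha$, and a small $\delta>0$. Apply Definition \ref{def:conc} in $Q_j$ with $\beta_j$. Choose $\lambda_j\ge j$ so large that the perturbation has $C^{0,\alpha}$ norm at most $2^{-j}\delta$ and $\dim\mathcal V_j\ge\lambda_j^{n-\gamma_*(\beta_j)-1/j}$. The sum of the perturbations converges in $C^{0,\alpha}$ and defines an elliptic system $H$.

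On $Q_j$ only the $j$-th perturbation is present. Hence $\mathcal V_j$ lies in the domain of $H$ and satisfies \eqref{eq:quasi}. By the spectral theorem, no nonzero element of $\mathcal V_j$ is orthogonal to all eigenfunctions with eigenvalue in $[\lambda_j^{2m}-1,\lambda_j^{2m}+1]$. With $\lambda_j^\pm=(\lambda_j^{2m}\pm2)^{1/(2m)}$, this gives
\[
\cN(\lambda_j^+)-\cN(\lambda_j^-)\ge\dim\mathcal V_j\ge\lambda_j^{\,n-\gamma_*(\alpha)-o(1)} .
\]
The increment of $W\lambda^n$ between the same points is $O(\lambda_j^{n-2})$. So the absolute value of the remainder is at least $\lambda_j^{n-\gamma_*(\alpha)-o(1)}$ at one of them.
\end{proof}

\section{Main results}\label{sec:main}
\begin{theorem}\label{thm:upper}
Every elliptic system with continuous coefficients on a closed $n$-manifold satisfies
\[
|\cN(\lambda)-W\lambda^n|\le C\lambda^n\Big(\omega(1/\lambda)+\frac1\lambda\Big)\qquad\text{for all }\lambda\ge1,
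\]
where $C$ depends only on the system and on the chosen charts.
\end{theorem}
\begin{proof}
For large $\lambda$, apply Theorem \ref{thm:regular} with $E=1\pm C\eps$ to the family of Lemma \ref{lem:approx}. For bounded $\lambda$, enlarge the constant.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $n\ge2$ and $0<\alpha<1$. In each of the following cases, provided that $\gamma_*(\alpha)<1$, there is an elliptic system on $\mathbb T^n$ of the stated type, with $\rho=1$ and real $C^{0,\alpha}$ coefficients, which satisfies \eqref{eq:failure}.
\begin{enumerate}[(i)]
\item Scalar operators of order $2m$, with $\displaystyle\gamma_*(\alpha)=\alpha+\frac{(n-1)\alpha}{2m+\alpha}$.
\item Second order systems of size $N=2\sum_{j=0}^k(n-1)^j$, with $\displaystyle\gamma_*(\alpha)=\alpha+\frac{(n-1)\alpha}{k+1}$.
\item Scalar second order operators, with $\displaystyle\gamma_*(\alpha)=\frac{4\alpha}{2+\alpha}$.
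\end{enumerate}
The coefficients can be taken arbitrarily close to constants in $C^{0,\alpha}$.
\end{theorem}
\begin{remark}\label{rem:fixed}
For scalar second order operators, \eqref{eq:hormander} can therefore fail when $\alpha<2/3$, by (iii). In dimension two it can fail when $\alpha<\sqrt3-1$, by (i). For scalar operators of order $2m$ it can fail when $\alpha^2+(2m+n-2)\alpha<2m$. We do not claim that these bounds are optimal for fixed $n$, $m$ and $N$.
\end{remark}
\begin{proof}
Combine Lemma \ref{lem:superposition} with Lemmas \ref{lem:scalar}, \ref{lem:systems} and \ref{lem:shells}.
\end{proof}

The upper bound also applies to systems that are elliptic only modulo a gauge. For $0\le k\le n$, let $\rho_k$ be a continuous density-valued inner product on $k$-forms, and let $\omega$ now be a common modulus of continuity of the $\rho_k$. Let $\cN_k(\lambda)$ count the eigenvalues in $(0,\lambda^2]$ of $d^*d$ on $k$-forms, where the adjoint is taken for these inner products. For $n=3$ and $k=1$, this is the Maxwell problem with permittivity $\rho_1$ and inverse permeability $\rho_2$. Put
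\[
W_k=(2\pi)^{-n}\int_{T^*M}\#\big\{\text{eigenvalues of }\rho_k^{-1}(\xi\wedge)^*\rho_{k+1}(\xi\wedge)\text{ in }(0,1]\big\}\,dx\,d\xi .
\]

\begin{theorem}\label{thm:maxwell}
For $0\le k\le n-1$,
\[
\cN_k(\lambda)=W_k\lambda^n+O\big(\lambda^n\omega(1/\lambda)+\lambda^{n-1}\big).
\]
\end{theorem}
\begin{proof}
The form domain of $d^*d+dd^*$ depends on the coefficients, so we mollify before fixing the gauge. As in Dodziuk \cite{Dodziuk}, the $j$-th positive eigenvalue of $d^*d$ is
\[
\inf_{\mathcal V}\ \sup_{0\ne v\in\mathcal V}\ \frac{\|v\|_{\rho_{k+1}}^2}{\inf\{\|u\|_{\rho_k}^2:\ du=v\}},
\]
where $\mathcal V$ ranges over the $j$-dimensional spaces of exact $L^2$ forms of degree $k+1$. This is the min--max principle on the orthogonal complement of $\ker d$. No derivatives of the coefficients occur in it. Hence mollifying all the $\rho_k$ at the scale $1/\lambda$ changes these eigenvalues by a factor $1+O(\eps)$. The same formula for the symbol shows that $W_k$ changes by $O(\eps)$.

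For the mollified inner products, $\lambda^{-2}(d^*d+dd^*)$ is a regular family in each degree. Indeed, (a) follows by comparison with a fixed smooth metric, using the formula above. Property (b) follows from the Leibniz rule and the exactness of the symbol complex. For $E>0$, the counting function of this family in degree $k$ is
\[
\cN_k^\lambda(\lambda\sqrt E)+\cN_{k-1}^\lambda(\lambda\sqrt E)+b_k .
\]
Here $\cN_k^\lambda$ refers to the mollified problem, $\cN_{-1}^\lambda=0$, and $b_k$ is the Betti number. The Weyl constant splits in the same way. Theorem \ref{thm:regular} and induction on $k$ give the asymptotics of $\cN_k^\lambda(\lambda\sqrt E)$ with error $O(\eps\lambda^n)$. Taking $E=1\pm C\eps$ completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:intro}}]
Part (i) is Theorem \ref{thm:upper} with $\omega(t)\lesssim t^\alpha$. For (ii), choose $m$ in Theorem \ref{thm:lower}(i), and $k$ in Theorem \ref{thm:lower}(ii), so large that $\gamma_*(\alpha)<\min\{\gamma,1\}$. The last assertion follows from (i) with $\alpha=1$ and (ii) with $\gamma=1$.
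\end{proof}

\end{document}
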